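\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\QI}{\mathrm{QIsom}}
\newenvironment{dimo}{\noindent\emph{Proof:}}{\hfill$\square$\medskip}

\title{Closed aspherical manifolds with\\ quasi-isometrically rigid hyperbolic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geqslant 6$ we construct closed aspherical $n$-manifolds $M$ such that $\pi_1(M)$ is Gromov hyperbolic and has finite index in its own quasi-isometry group. As a consequence, a closed aspherical manifold whose fundamental group is quasi-isometric to $\pi_1(M)$ shares a finite cover with $M$.

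We also show that in each dimension these groups fall into infinitely many quasi-isometry classes, and that every torsion-free hyperbolic group is a quasi-convex subgroup of one of them.
\end{abstract}

\noindent
A finitely generated group is \emph{quasi-isometrically rigid} if its left translations account for all its quasi-isometries, up to bounded distance and finite index (see Section~\ref{s:prel}). Such a group can be recovered, up to finite groups, from its large-scale geometry alone.

Several hyperbolic groups are known to be rigid. Kapovich and Kleiner~\cite{KK} found examples whose rigidity can be read in the topology of the boundary. Frigerio~\cite{Fri} proved rigidity for compact hyperbolic manifolds of dimension at least $3$ with non-empty geodesic boundary (see also~\cite{BKM}), and Bourdon and Kleiner~\cite{BK} gave further examples with Sierpi\'nski carpet boundary. In quaternionic hyperbolic spaces~\cite{Pan}, in Fuchsian buildings~\cite{BP1,Xie} and in the singular spaces of~\cite{Laf} every quasi-isometry is close to an isometry, although the isometry group need not be discrete.

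Closed manifolds are harder to handle, because the boundary of their fundamental group has neither holes nor branches which a quasi-isometry would have to respect. The locally symmetric ones have uncountable quasi-isometry groups. It is a well-known problem to find a closed aspherical manifold whose fundamental group is hyperbolic and rigid, the usual candidates being the Gromov--Thurston manifolds~\cite{GT} (see~\cite{Kle} and~\cite[Chapter 25]{DK} for this circle of questions). We know of no example in the literature. The closest results are due to Mj~\cite{Mj}. He proved finite index theorems for hyperbolic Poincar\'e duality groups when the quasi-isometries are assumed to preserve a pattern of quasi-convex subsets, and either the quasi-isometries are uniform and the conformal dimension is small, or the pattern is filling and has codimension one.

In this paper we solve the existence problem in every dimension $n\geqslant 6$. The source of rigidity is the argument of~\cite{Fri}. A quasi-isometry which respects the faces of a hyperbolic polyhedron extends to $\Hy^n$ by reflections. The extension is conformal at infinity, since it sends arbitrarily small round spheres around almost every point to round spheres. Our manifolds are assembled from hyperbolic pieces with right-angled corners, in the manner of Charney and Davis~\cite{CD} and of the relative hyperbolizations in~\cite{Bel,AOS}, and this argument applies to each piece.

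The difficulty is to make quasi-isometries respect the pieces. Following Bourdon~\cite{Bou} and Bourdon and Kleiner~\cite{BK}, we use functions with $p$-summable gradient. The pieces are black or white, and for some $p>n-1$ we need all these functions to be constant on the limit set of each black piece. No hyperbolic piece has this property by itself. Our main new tool is a hyperbolic piece with equally many ``input'' and ``output'' boundary components, on which such a function is constant at infinity as soon as it is constant at infinity on each input (Proposition~\ref{p:transmit}). Constancy can then be passed from a single source along a chain of any length.

Our method does not cover dimensions $4$ and $5$, nor the Gromov--Thurston manifolds themselves. We do not claim that our examples carry negatively curved Riemannian metrics, or that their boundaries at infinity are topological spheres.

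\section{Preliminaries and statements}\label{s:prel}

Here we state our results and collect the facts about hyperbolic groups which enter the proofs.

\paragraph{Rigid manifolds}
We denote by $\QI(\Gamma)$ the group of self-quasi-isometries of a finitely generated group $\Gamma$, two of them being identified when they lie at bounded distance. If $\Gamma$ is torsion-free, hyperbolic and non-elementary, then $\Gamma$ embeds in $\QI(\Gamma)$ by left translations, and $\QI(\Gamma)$ acts faithfully by homeomorphisms on $\partial\Gamma$.

\begin{teo}\label{t:main}
Let $G$ be a hyperbolic group which is the fundamental group of a finite aspherical complex of dimension $j$, and let $n\geqslant\max\{6,2j+1\}$. Then there is a closed aspherical PL $n$-manifold $M$ such that $\Gamma=\pi_1(M)$ is hyperbolic, contains $G$ as a quasi-convex subgroup, and has finite index in $\QI(\Gamma)$.
\end{teo}

The group $G$ may be trivial, and every torsion-free hyperbolic group satisfies the hypothesis for some $j$. The theorem and the next two corollaries are proved in Section~\ref{s:main}.

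\begin{cor}\label{c:rigid}
Let $M$ and $\Gamma$ be as above. A finitely generated group quasi-isometric to $\Gamma$ maps with finite kernel onto a finite-index subgroup of $\QI(\Gamma)$. If this group is the fundamental group of a closed aspherical manifold $M'$, then $M$ and $M'$ have homeomorphic finite covers.
\end{cor}

\begin{cor}\label{c:many}
For each $n\geqslant 6$, the rigid hyperbolic fundamental groups of closed aspherical $n$-manifolds form infinitely many quasi-isometry classes.
\end{cor}

\paragraph{Limit sets}
Let $H,H'$ be quasi-convex subgroups of a hyperbolic group $\Gamma$. We use the following standard facts without further mention. The limit set $\Lambda(H)\subset\partial\Gamma$ is a copy of $\partial H$, it is nowhere dense if $H$ has infinite index, and $\Lambda(H)\cap\Lambda(H')=\Lambda(H\cap H')$. A closed $H$-invariant subset of $\partial\Gamma$ with at least two points contains $\Lambda(H)$. A quasi-isometry taking $\Lambda(H)$ onto $\Lambda(H')$ induces a quasi-isometry from $H$ to $H'$.

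\paragraph{The $\ell^p$-equivalence relation}
Let $A_p(\Gamma)$ be the space of continuous functions $u:\Gamma\cup\partial\Gamma\to\R$ such that $\sum|u(\gamma)-u(\gamma')|^p<\infty$, where the sum runs over the edges of a Cayley graph. Two points of $\partial\Gamma$ are \emph{$p$-equivalent} if no $u\in A_p(\Gamma)$ separates them. The equivalence classes are closed and are preserved by quasi-isometries. For large $p$ they are single points (see~\cite{BK}).

We say that a subset of $\partial\Gamma$ is \emph{collapsed} if it lies in one class. If $H$ is quasi-convex and $\partial H$ is collapsed, then so is $\Lambda(H)$, by restriction of functions. We need the following two results.

\begin{teo}[\cite{BP2}]\label{t:BP}
For every $p>1$ there is a finite aspherical $2$-complex whose fundamental group $T$ is non-elementary hyperbolic and has collapsed boundary.
\end{teo}

One takes a torsion-free uniform lattice in a right-angled Fuchsian building which is thick enough for the conformal dimension of its boundary to exceed $p$.

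\begin{teo}[{\cite[Theorem 1.2]{BK}}]\label{t:BK}
For every $\alpha\in(0,1)$ there is $D\geqslant1$ with the following property. Let $\mathcal C$ be a countable family of closed subsets of positive diameter in a bounded metric space, and suppose that $\mathrm{dist}(C,C')\geqslant D\min\{\mathrm{diam}\,C,\mathrm{diam}\,C'\}$ for distinct $C,C'\in\mathcal C$. Then any two distinct points which do not lie in a common member of $\mathcal C$ are separated by an $\alpha$-H\"older function which is constant on each member of $\mathcal C$.
\end{teo}

\paragraph{Splittings}
We use the combination theorem in the following form~\cite{BF,Ka2}. Consider a finite graph of hyperbolic groups with quasi-convex edge groups, and suppose that long segments of the Bass--Serre tree have trivial stabilizers. Then the fundamental group is hyperbolic and the vertex groups are quasi-convex in it.

Now let a hyperbolic group $H$ act cocompactly on a tree, with infinite quasi-convex edge stabilizers. The vertex stabilizers are then quasi-convex, and we write $\Lambda_v$ and $\Lambda_e$ for the limit sets associated with vertices and edges. We recall the structure of $\partial H$ (see~\cite[Section 1]{Bow1}). The points lying in no $\Lambda_v$ correspond injectively to ends of the tree. Each edge $e$ divides $\partial H$ into two closed \emph{halves} which meet in $\Lambda_e$. The halves lying beyond the edges at a fixed vertex have diameters tending to $0$.

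Suppose that the vertices are invariantly divided into \emph{nodes} and \emph{blocks}, and that each edge joins a node to a block. We call the splitting \emph{tight} if for each block $b$ the sets $\Lambda_e$, $e\ni b$, are pairwise disjoint, and each $\Lambda_b\setminus\Lambda_e$ is connected and dense in $\Lambda_b$.

\begin{lemma}\label{l:tree}
In a tight splitting the limit sets of the nodes are pairwise disjoint. Together with the topology of $\partial H$, they determine the limit sets of the blocks.
\end{lemma}
\begin{dimo}
The segment between two nodes $v\neq v'$ contains two edges $e,e'$ at the same block, so $\Lambda_v\cap\Lambda_{v'}\subset\Lambda_e\cap\Lambda_{e'}=\emptyset$. It follows that for a block $b$ and a node $w$, the set $\Lambda_b\cap\Lambda_w$ equals $\Lambda_e$ if an edge $e$ joins $b$ to $w$, and is empty otherwise.

If a node $w$ lies strictly between $v$ and $v'$, then the halves of a suitable edge at $w$ show that $\Lambda_w$ separates $\Lambda_v$ from $\Lambda_{v'}$. If instead $v,v'$ are adjacent to a block $b$, then for any third node $w$ the connected set $\Lambda_b\setminus\Lambda_w$ meets both $\Lambda_v$ and $\Lambda_{v'}$. So the topology tells us which pairs of nodes are at distance $2$. Hence it tells us which sets of nodes are the sets of neighbours of blocks. Finally, $\Lambda_b$ is the set of limits of sequences $\xi_i\in\Lambda_{v_i}$, where the $v_i$ are distinct neighbours of $b$.
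\end{dimo}

\section{Hyperbolic polyhedra with right-angled corners}\label{s:poly}

From now on $n\geqslant6$ and $d=n-1$, so that $\partial\Hy^n=S^d$. In this section we describe the universal coverings of our pieces, and we adapt the argument of~\cite{Fri} to them.

\paragraph{Sparse polyhedra}
A family of hyperplanes of $\Hy^n$ is \emph{$R$-sparse} if any two of them are orthogonal or lie at distance at least $R$. We always assume that $R$ exceeds a suitable constant depending only on $n$. An \emph{$R$-sparse polyhedron} $P$ is the closure of a complementary component of a non-empty $R$-sparse family. Its faces of codimension one and two are its \emph{facets} and \emph{ridges}. We call $P$ \emph{periodic} if a discrete torsion-free group of isometries acts cocompactly on it. For $A\subset\Hy^n$ we write $\Lambda(A)$ for the set of points at infinity of $A$.

Let $H$ be the hyperplane of a facet $F$. The hyperplane of any other facet is orthogonal to $H$ or disjoint from it, so the orthogonal projection onto $H$ takes $P$ into $F$. By composing projections we see that facets with pairwise orthogonal hyperplanes have a common point. In particular, facets in different components of $\partial P$ have hyperplanes at distance at least $R$.

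\begin{lemma}\label{l:qc}
There is $c=c(n)$ with the following property. Let $Y$ be a union of hyperplanes of an $R$-sparse family, or a union of proper faces of an $R$-sparse polyhedron. Then distinct components of $Y$ lie at distance at least $R$. Each component is simply connected, and its convex hull lies in its $c$-neighbourhood.
\end{lemma}
\begin{dimo}
Call \emph{cells} the hyperplanes or faces which make up $Y$. Let $x,x'$ be points of cells $A,A'$ at distance less than $R$. The hyperplanes defining $A$ and $A'$ are pairwise equal or orthogonal, so the projection $x''$ of $x$ to the span of $A'$ lies in $A\cap A'$. The triangle $xx''x'$ has a right angle at $x''$. Thus $x$ and $x'$ are joined in $Y$ by a path of length at most $2\,\mathrm{dist}(x,x')$.

This proves the first assertion. It also shows that shortest paths in $Y$ are $2$-quasi-geodesics of $\Hy^n$ up to scale $R$. By the local-to-global principle they are quasi-geodesics with constants independent of $R$. So each component is uniformly quasi-convex, which gives the bound on the convex hull. It is also uniformly hyperbolic in its path metric, so its fundamental group is normally generated by loops of length bounded independently of $R$. The cells which meet such a loop have a common point, so their union is contractible.
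\end{dimo}

In particular, distinct components of $Y$ have no common point at infinity.

\begin{lemma}\label{l:span}
Let $P$ be an $R$-sparse polyhedron.
\begin{enumerate}
\item Every face of dimension at least $2$ is unbounded.
\item If $A$ is $P$ or a facet of $P$, then $\Lambda(A)$ spans the same subspace as $A$.
\item If $E$ is a component of $\partial P$, then $\Lambda(E)\neq\Lambda(P)$.
\end{enumerate}
\end{lemma}
\begin{dimo}
A bounded face would contain a compact polygon, whose boundary is a union of faces which is not simply connected. This proves (1).

For (2), take $x$ in a minimal face of $A$. The hyperplanes of the facets not containing $x$ lie at distance at least $R$ from $x$. Otherwise one of them would be orthogonal to all those through $x$, and would cut out a smaller face. A ray from $x$ pointing into $A$ either stays in $A$, or leaves it through an unbounded face lying in one of these distant hyperplanes. So, as seen from $x$, the set $\Lambda(A)$ is $O(e^{-R})$-dense among the directions pointing into $A$. These directions include a full orthant, so $\Lambda(A)$ lies in no smaller round sphere.

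For (3), use the same argument with $A=P$ and $x\in E$. It gives a ray from $x$ to $\Lambda(P)$ which is close to the diagonal of the orthant. This ray leaves the $c$-neighbourhood of $\partial P$, so its endpoint is not in $\Lambda(E)$.
\end{dimo}

\paragraph{Holes}
Each facet of $P$ cuts off an open round ball of $S^d$. The \emph{hole} $O(E)$ of a component $E$ of $\partial P$ is the union of the balls cut off by the facets in $E$. The holes are connected, open and pairwise disjoint, and their union is $S^d\setminus\Lambda(P)$. Their diameters tend to $0$, by Lemma~\ref{l:qc}. A point of the frontier of $O(E)$ belongs to $\Lambda(P)$, and it lies on the sphere of a facet in $E$ or is a limit of such spheres. Hence $\overline{O(E)}=O(E)\cup\Lambda(E)$.

\begin{lemma}\label{l:conn}
Let $P$ be periodic and let $E$ be a component of $\partial P$. Then $S^d\setminus\overline{O(E)}$ is connected, and $\Lambda(P)\setminus\Lambda(E)$ is connected and dense in $\Lambda(P)$.
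\end{lemma}
\begin{dimo}
The stabilizer of $E$ is quasi-convex, and it has infinite index by Lemma~\ref{l:span}(3). This gives the density.

Let $d_F$ be the distance from the hyperplane of a facet $F\subset E$. Consider on $P$ the vector field $\sum_F\theta(d_F)\nabla d_F$, where $\theta\geqslant0$ is smooth, equals $1$ on $[0,c+1]$ and vanishes beyond $c+2$. For orthogonal facets we have $\langle\nabla d_F,\nabla d_{F'}\rangle=\tanh d_F\tanh d_{F'}\geqslant0$. So in time $c+1$ the flow moves $P$ off the $c$-neighbourhood of $E$.

Apply this flow to the geodesic joining two points of $\Lambda(P)\setminus\Lambda(E)$. We get a path with the same endpoints which avoids the closed convex hull of $E$. Pushing it to infinity along the rays normal to the hull, we join the two points in $S^d\setminus\Lambda(E)$. So $\Lambda(P)\setminus\Lambda(E)$ lies in one component of $S^d\setminus\Lambda(E)$. This component contains the closures of all the other holes, so it equals $S^d\setminus\overline{O(E)}$.

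The closed sets $\overline{O(E)}$ and $S^d\setminus O(E)$ are now known to be connected. Since $S^d$ is unicoherent, their intersection $\Lambda(E)$ is connected. The same holds for every boundary component. Hence a partition of $\Lambda(P)\setminus\Lambda(E)$ into two open sets extends over the other holes to such a partition of $S^d\setminus\overline{O(E)}$, and must be trivial.
\end{dimo}

\paragraph{Mirroring along the facets}
The following proof is the one in~\cite[Section 3]{Fri}, with corners allowed.

\begin{prop}\label{p:mirror}
Let $f:P\to P'$ be a quasi-isometry between periodic $R$-sparse polyhedra. Suppose that there is a bijection $F\mapsto F'$ between their facets such that $\partial f(\Lambda(F))=\Lambda(F')$. Then $\partial f$ is induced by a unique isometry $P\to P'$.
\end{prop}
\begin{dimo}
Ridges are unbounded, so two distinct facets are orthogonal exactly when they share a point at infinity. The bijection therefore defines an isomorphism $\rho\mapsto\rho'$ between the groups generated by the reflections in the facets. These groups have fundamental domains $P$ and $P'$.

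By periodicity, every point of a facet $F$ is uniformly close to a geodesic line in $F$. By the Morse lemma, $f(F)$ lies in a uniform neighbourhood of $F'$. So the formula $\overline f(\rho x)=\rho'f(x)$ defines a self-map of $\Hy^n$, up to a bounded ambiguity on the walls. A unit segment meets boundedly many tiles, so $\overline f$ is coarsely Lipschitz. The same construction applies to a quasi-inverse of $f$. Hence $\overline f$ is a quasi-isometry, and $\partial\overline f$ is quasi-conformal. By equivariance, $\partial\overline f$ takes the sphere of each wall to a round sphere.

The limit set $\Lambda(P)$ of a convex cocompact group has measure zero when it is not all of $S^d$. So almost every $\xi\in S^d$ lies in no translate of $\Lambda(P)$. A ray to such a point crosses infinitely many walls, so $\xi$ lies in arbitrarily small balls bounded by spheres of walls. At almost every $\xi$ the map $\partial\overline f$ also has an invertible differential~\cite{Mos}. Rescaling those balls to unit size, we see that the differential takes a round sphere to a round sphere, so it is conformal. A quasi-conformal map which is conformal almost everywhere is the trace of an isometry~\cite{Mos}. This isometry matches the hyperplanes of corresponding facets and takes $\Lambda(P)$ to $\Lambda(P')$. By Lemma~\ref{l:span}(2) it takes $P$ to $P'$ and is unique.
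\end{dimo}

\section{A hyperbolic piece which transmits collapse}\label{s:black}

This section contains the analytic part of the proof. In it, $C$ denotes constants depending only on $n$, and $o(1)$ denotes quantities which tend to $0$ uniformly as $R\to\infty$.

\paragraph{Choice of constants}
Set $q=d/(d-1)$, $\beta=2^{1/(d-1)}$ and $\lambda=2e^c+1$. Let $\omega$ be the volume of the unit ball of $\R^d$. The \emph{shell} $\{1\leqslant|x|\leqslant\beta\}$ has volume $(2^q-1)\omega$. Since $d\geqslant5$, we have
\begin{equation}\label{e:num}
(2^q-1)^2\leqslant(2^{5/4}-1)^2<2 .
\end{equation}
We choose $\varepsilon>0$ and Lipschitz functions $\zeta:\R^d\to(0,1]$ and $\psi:\R^d\to[1,\infty)$ such that $\zeta=1$ for $|x|\geqslant1-\varepsilon$, $\psi\geqslant2+\varepsilon$ on the shell, and $\psi=1$ for $|x|\geqslant2$. We define three \emph{profiles} and their masses by
\[
\pi_{\rm in}=\zeta,\qquad \pi_{\rm out}=\zeta\psi^q,\qquad \pi_{\rm col}(x)=\psi(x/\lambda)^q,\qquad \mu_*=\int_{\R^d}(\pi_*-1).
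\]
Take $\zeta$ close to the indicator function of $\{|x|\geqslant1\}$, and $\psi-1$ close to that of the shell. Then $\mu_{\rm in}+\mu_{\rm out}$ is close to $((2^q-1)^2-2)\omega$, so by~(\ref{e:num}) we can make it negative. We then fix an integer $m$ and $\delta>0$ such that
\begin{equation}\label{e:mean}
m(\mu_{\rm in}+\delta)+m(\mu_{\rm out}+\delta)+n(\mu_{\rm col}+\delta)<0 .
\end{equation}
All these choices depend only on $n$.

\paragraph{An arithmetic manifold}
The piece will be cut out of a congruence manifold.

\begin{lemma}\label{l:arith}
For arbitrarily large $R$ there is a closed orientable arithmetic hyperbolic $n$-manifold $N$ of simplest type, containing connected, embedded, two-sided totally geodesic hypersurfaces $V_1,\dots,V_{n+2m}$, all isometric to one closed manifold $V$, such that:
\begin{enumerate}
\item their lifts form an $R$-sparse family $\calH$;
\item $V_1,\dots,V_n$ meet orthogonally at some point, while each $V_i$ with $i>n$ is disjoint from all the other hypersurfaces;
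\item the injectivity radius and the first positive Laplace eigenvalue of $N$ are at least $1/C$, and $\log\mathrm{vol}\,N\leqslant CR$.
\end{enumerate}
\end{lemma}
\begin{dimo}
Let $\Delta$ be the cocompact lattice of isometries defined by the form $x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$ over $\Z[\sqrt2]$. Let $s\equiv3\pmod 8$ be a large prime, so that $\Z[\sqrt2]/(s)$ is a field with $s^2$ elements. Let $N$ be the quotient of $\Hy^n$ by the principal congruence subgroup $\Delta(s)$, and set $R=\log s$. The eigenvalue bound in (3) is the theorem of Burger and Sarnak~\cite{BS}, and the other two bounds are clear.

The Galois conjugate form is positive definite. So if $v,w$ are integral unit vectors, the conjugate of $\langle v,w\rangle$ has absolute value at most $1$. Call a residue modulo $s$ \emph{bad} if it has a representative of absolute value at most $s$ whose conjugate has absolute value at most $1$. There are $O(s)$ bad residues. There are at least $s^{2n}/2$ unit vectors modulo $s$, and at most $2s^{2n-2}$ of them have a prescribed product with a given one. By strong approximation~\cite{PR}, they are all reductions of vectors in the orbit $\Delta e_1$.

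Starting from the coordinate vectors $v_i=e_i$, $1\leqslant i\leqslant n$, we can therefore choose $v_{n+1},\dots,v_{n+2m}\in\Delta e_1$ one at a time, so that no new vector has a bad product with an earlier one. Let $V_i$ be the image of $v_i^\perp$ in $N$. These hypersurfaces are isometric, since $\Delta$ normalizes $\Delta(s)$.

Take distinct $v\in\Delta(s)v_i$ and $w\in\Delta(s)v_j$. If $i\neq j$ and $\max\{i,j\}>n$, then $|\langle v,w\rangle|>s$ by construction. If $i=j$ or $i,j\leqslant n$, then $\langle v,w\rangle-\langle v_i,v_j\rangle$ is a multiple of $s$ whose conjugate has absolute value at most $2$. So it vanishes or has absolute value at least $s^2/2$. When $i=j$ it cannot vanish, by the Cauchy--Schwarz inequality for the conjugate form. Thus $v^\perp$ and $w^\perp$ lie at distance at least $\log s$, except that they may be orthogonal when $i\neq j$ and $i,j\leqslant n$. The remaining assertions follow.
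\end{dimo}

\paragraph{The black piece}
Let $B$ be the compact manifold with right-angled corners obtained by cutting $N$ along all the $V_i$. The $2m$ boundary components coming from $V_{n+1},\dots,V_{n+m}$ are its \emph{inputs}, and those coming from $V_{n+m+1},\dots,V_{n+2m}$ are its \emph{outputs}. A facet coming from $V_i$ with $i\leqslant n$ is \emph{coloured}, and has colour $i$. Accordingly, each $H\in\calH$ has type in, out or col, and we write $\mu_H$ for the corresponding mass.

For large $R$ the manifold $B$ is connected. Indeed, the inward normal segments of length less than $R/2$ issuing from the facets cover each point at most $n$ times. So the volume of each component is at least $R/2n$ times the area of its boundary. On the other hand, the Cheeger constant of $N$ is at least $1/C$, by Buser's inequality~\cite{Bus}. So each component has more than half the volume of $N$.

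\begin{prop}\label{p:transmit}
If $R$ is large enough, there is $p_0>d$ with the following property. Let $d<p<p_0$, and let $u\in A_p(\pi_1(B))$ be constant on the sphere at infinity of each lift of an input. Then $u$ is constant on $\partial\pi_1(B)$.
\end{prop}

The proof occupies the rest of the section. We restrict $u$ to a horosphere, fill in the holes by reflection, and estimate the total variation. An output doubles the weight carried by its shell, while an input removes a ball from the domain of integration. By~(\ref{e:num}) the second effect is the stronger one in $L^q$. The spectral gap ensures that the two effects occur equally often.

\paragraph{A small potential}
We use the half-space model $\{(x,y):x\in\R^d,\ y>0\}$, and we write $x_H$ and $r_H$ for the centre and the radius of a hemisphere $H$. Set $\ell=R/6$. The $\ell$-neighbourhood of the unit hemisphere is given by $\big||x|^2+y^2-1\big|\leqslant2y\sinh\ell$. It lies in $\{|x|,y\leqslant e^\ell\}$, its measure with respect to $dx\,dy/y$ is comparable to $e^{d\ell}$, and its slice at height $y\leqslant1$ has volume at most $Cye^{d\ell/2}$.

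For $H\in\calH$ let $k_H$ be $\kappa$ times the indicator function of the $\ell$-neighbourhood of $H$. We normalize the constant $\kappa$ so that the first of the following formulas holds for every hemisphere. Then $\kappa\leqslant Ce^{-d\ell}$, and the second formula holds as well:
\begin{equation}\label{e:k}
\iint k_H\,dx\frac{dy}{y}=r_H^d,\qquad \int k_H(x,y)\,dx\leqslant Ce^{-d\ell/2}\,y\,r_H^{d-1}\quad\text{for }y\leqslant r_H .
\end{equation}
The function $\Theta=\sum_{H\in\calH}(\mu_H+\delta)k_H$ descends to $N$, and at most $n$ of its terms are non-zero at any point. Since the $V_i$ have the same volume, its mean $\overline\Theta$ is negative by~(\ref{e:mean}).

\begin{lemma}\label{l:pot}
There is a function $\varphi$ on $N$ whose Laplacian is $\Theta-\overline\Theta$, and such that $|\varphi|+|\nabla\varphi|=o(1)$.
\end{lemma}
\begin{dimo}
Apply the heat semigroup to $\Theta-\overline\Theta$. At any time $\tau$ the result is bounded by $C\kappa$. For $\tau\geqslant1$ it is also bounded by $C\kappa(\mathrm{vol}\,N)^{1/2}e^{-\tau/C}$, by Lemma~\ref{l:arith}(3). Integrating in $\tau$ and changing sign, we get a solution with $|\varphi|\leqslant C\kappa R=o(1)$. The bound on the gradient follows from interior elliptic estimates.
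\end{dimo}

We set $\eta=\min\{R^{-2},|\overline\Theta|/2\}$. This positive number does not depend on the choice of the half-space model.

\paragraph{Active hemispheres}
Let $P\subset\Hy^n$ be the universal covering of $B$, bounded by hyperplanes of $\calH$. Fix two distinct input facets $H_1,H_2$ of $P$. Choose the model so that $\infty\in O(H_1)$ and $r_{H_2}>1$. Then $P$ lies under the hemisphere $H_1$, and all the holes other than $O(H_1)$ are bounded.

To each component $E$ of $\partial P$ which is not an input we assign the hyperplane $H_E$ of one of its facets, and a ball $D_E\supset O(E)$ concentric with $H_E$. If $E$ is an output, we take $H_E=E$ and $D_E=O(E)$. Otherwise, by Lemma~\ref{l:qc}, $E$ contains a point of height at least $\frac12e^{-c}\,\mathrm{diam}\,O(E)$. We take for $H_E$ the hyperplane of a facet through this point, and we give $D_E$ radius $\lambda r_{H_E}$. We call $E$ \emph{small} if $r_{H_E}\leqslant1$, and \emph{large} otherwise. There are finitely many large components.

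\begin{lemma}\label{l:sep}
Let $E$ be small and let $E'\neq E$ be a component of $\partial P$. If $E'$ is $H_1$ or $H_2$, or if $r_{H_{E'}}\geqslant r_{H_E}$, then the doubled ball $2D_E$ misses $\overline{O(E')}$.
\end{lemma}
\begin{dimo}
The centre of $D_E$ is not in $O(E')$. So if the statement fails, $2D_E$ contains a point of $\Lambda(E')$. Another point of $\Lambda(E')$ lies at distance at least $r_{H_E}$ from it. The geodesic joining the two passes within $C$ of $H_E$ and stays within $c$ of $E'$. But $H_E$ and $E'$ lie at distance at least $R$.
\end{dimo}

A hemisphere $H\in\calH$ is \emph{active} if $r_H\leqslant1$ and either $H$ has type in or out, or $H=H_E$ for some $E$. Distinct active hemispheres lie at distance at least $R$. For active $H$ let $\pi_H(x)$ be the profile of its type, evaluated at $(x-x_H)/r_H$. For $t>0$ we set
\[
\Pi_t(x)=\exp(-e^{-R}|x|)\prod_{H\text{ active},\ r_H>t}\pi_H(x).
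\]
Say that $H$ \emph{affects} $x$ if $|x-x_H|\leqslant2\lambda r_H$. In this case $(x,r_H)$ lies within $C$ of $H$. So the radii of the active hemispheres affecting a given point differ by factors of at least $e^{R-C}$. The profiles are bounded above and away from zero, so for large $R$ we get
\begin{equation}\label{e:slow}
(\Pi_t/\Pi_{t'})^{\pm1}\leqslant C(t'/t)^{1/4}\qquad\text{for }t\leqslant t'.
\end{equation}
Next let $H\neq H'$ be active with $r_{H'}\geqslant r_H$, and suppose that $H'$ affects a point $x$ with $|x-x_H|\leqslant e^\ell r_H$. Then $R\leqslant2\ell+\log(r_{H'}/r_H)+C$, so $r_{H'}\geqslant e^{R/2}r_H$. Since $|\nabla\log\pi_{H'}|\leqslant C/r_{H'}$, summing a geometric series gives
\begin{equation}\label{e:flat}
\Pi_y(x)=(1+o(1))\,\Pi_{r_H}(x_H)\qquad\text{for }|x-x_H|\leqslant e^\ell r_H,\quad r_H\leqslant y\leqslant e^\ell r_H .
\end{equation}

\begin{lemma}\label{l:decay}
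If $R$ is large enough, then $t^{-\eta}\int\Pi_t\,dx$ stays bounded as $t\to0$.
\end{lemma}
\begin{dimo}
Set $Z=1-d\cdot\varphi+y\,\partial_y\varphi$. By Lemma~\ref{l:pot} we have $Z=1+o(1)$. The hyperbolic Laplacian is $y^2\nabla_x^2+(y\partial_y)^2-d\cdot y\partial_y$, so
\[
-y\,\partial_yZ=\overline\Theta-\Theta+y^2\nabla_x^2\varphi .
\]
Let $J(t)=t^{-\eta}\int\Pi_t(x)Z(x,t)\,dx$. For $t<1$, integrating in $y$ and then by parts in $x$, we obtain
\begin{align*}
J(t)=J(e^\ell)&+\sum_{H\text{ active},\ r_H>t}r_H^{-\eta}\int\Pi_{r_H}(\pi_H-1)\,Z(\cdot,r_H)\,dx\\
&+\int_t^{e^\ell}\!\!\int y^{-\eta}\Big[(\eta Z+\overline\Theta)\Pi_y-y^2\nabla\Pi_y\cdot\nabla_x\varphi-\Theta\,\Pi_y\Big]dx\,\frac{dy}{y}.
\end{align*}
Put $a_H=r_H^{d-\eta}\,\Pi_{r_H}(x_H)$. By~(\ref{e:flat}), the term indexed by $H$ in the sum equals $(\mu_H+o(1))a_H$. We now estimate the three terms in brackets. Below, ``bounded'' means bounded independently of $t$.

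The first term is non-positive, by the choice of $\eta$.

In the second term we have $y|\nabla_x\varphi|=o(1)$, and
\[
y|\nabla\Pi_y(x)|\leqslant\Pi_y(x)\Big(e^{-R}y+C\sum y/r_H\Big),
\]
where the sum runs over the active $H$ with $r_H>y$ which affect $x$. By~(\ref{e:slow}), the part containing $e^{-R}y$ has bounded integral. By~(\ref{e:slow}) and~(\ref{e:flat}), each active $H$ with $r_H>t$ contributes $o(1)a_H$.

In the third term we treat the summands of $\Theta$ in four groups.
\begin{itemize}
\item Let $H$ be active with $r_H>t$. On the part of the support of $k_H$ where $y\geqslant r_H$, we can use~(\ref{e:flat}) and $y^{-\eta}=(1+o(1))r_H^{-\eta}$. The part where $y<r_H$ contributes $o(1)a_H$, by~(\ref{e:k}), (\ref{e:slow}) and~(\ref{e:flat}). So $H$ contributes $-(\mu_H+\delta+o(1))a_H$.
\item An inactive $H$ with $t<r_H\leqslant1$ has type col. Since $\mu_{\rm col}\geqslant0$, its contribution is non-positive.
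\item Consider the hyperplanes which are vertical or have radius greater than $1$. At height $y\leqslant1$, their $\ell$-neighbourhoods cover a fraction $O(y)$ of each unit cube, with a constant depending on $R$. By~(\ref{e:slow}), their total contribution is bounded.
\item If $r_H\leqslant t$, then $k_H$ vanishes for $y>e^\ell t$. By~(\ref{e:slow}), all these hemispheres together contribute at most $C\kappa e^{\ell/4}J(t)=o(1)J(t)$.
\end{itemize}
Altogether, each active $H$ with $r_H>t$ contributes $(-\delta+o(1))a_H$, which is negative for large $R$. Hence $(1-o(1))J(t)$ is bounded from above.
\end{dimo}

\paragraph{Filling the holes}
Let $v$ be a bounded function of class $W^{1,1}$ on the shell. We extend it to the unit ball by setting
\[
v(r\theta)=v(\varrho\theta),\qquad\text{where }|\theta|=1\text{ and } r^{d-1}+\varrho^{d-1}=2 .
\]
The map $r\theta\mapsto\varrho\theta$ has differential of norm $\varrho/r$, and its Jacobian also has absolute value $\varrho/r$. So the extension is of class $W^{1,1}$, and
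\begin{equation}\label{e:fill}
\int_{\rm ball}|\nabla v|\leqslant\int_{\rm shell}|\nabla v| .
\end{equation}
By rescaling, we can fill any ball from its shell in this way.

\medskip\noindent\emph{Proof of Proposition~\ref{p:transmit}:}
Define $p_0$ by $1-d/p_0=\eta/q$. Let $u_H$ be the value of $u$ on the sphere of an input facet $H$ of $P$. These spheres are dense in $\Lambda(P)$, so it suffices to show that $u_{H_1}=u_{H_2}$.

A partition of unity turns $u$ into a bounded Lipschitz function $U$ on $P$ with $|\nabla U|\in L^p$ and with the same values at infinity. A function on $\Hy^d$ which tends to $0$ at infinity has $L^p$-norm bounded by a constant times that of its gradient. So on the unit collar of an input facet $H$, the $L^p$-norm of $U-u_H$ is bounded by a constant times that of $\nabla U$. Using cut-off functions on these collars, we can therefore assume that $U=u_H$ on each input facet $H$. We extend $U$ by the constant $u_H$ to the half-space beyond $H$.

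Fix a small $t>0$ and set $v_0=U(\cdot,t)$. Let $E_1,\dots,E_k$ be the small components having a facet whose hemisphere reaches height $t$, listed by increasing $r_{H_{E_i}}$. The function $v_0$ is defined outside their holes and those of the large components. Let $v_i$ be obtained from $v_{i-1}$ by discarding its values on $D_{E_i}$ and filling this ball from its shell. By Lemma~\ref{l:sep}, the shell does lie in the domain of $v_{i-1}$.

Let $\psi_i$ be the function $\psi$ rescaled to the ball $D_{E_i}$, and set $w_i=\prod_{j>i}\psi_j$. The argument which gave~(\ref{e:flat}) shows that, for large $R$, the function $w_i$ varies by a factor of at most $1+\varepsilon$ on $2D_{E_i}$. Since $\psi_i\geqslant2+\varepsilon$ on the shell, inequality~(\ref{e:fill}) gives $\int|\nabla v_i|w_i\leqslant\int|\nabla v_{i-1}|w_{i-1}$. Hence
\begin{equation}\label{e:chain}
\int|\nabla v_k|\leqslant\int_{P_t}|\nabla v_0|\,w_0,\qquad\text{where }P_t=\{x:(x,t)\in P\}.
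\end{equation}

We claim that $w_0^q=O(\Pi_t)$ on $P_t$, uniformly in $t$. First, the sets $P_t$ lie in a fixed ball, on which the exponential factor of $\Pi_t$ is bounded from below. Second, each $\psi_i^q$ appears in $\Pi_t$ unless $t/\lambda\leqslant r_{H_{E_i}}\leqslant t$. Third, $P$ lies outside every active hemisphere $H$, so the factor $\zeta$ of $\pi_H$ equals $1$ on $P_t$ unless $r_H\leqslant t/\sqrt\varepsilon$. At a given point, at most one hemisphere is involved in these exceptions. The remaining factors of $\Pi_t$ are at least $1$, so the claim holds.

Since $\int t^{p-d}\int_{P_t}|\nabla v_0|^p\,dx\,dt/t$ is finite, there is a sequence $t\to0$ along which $\|\nabla v_0\|_{L^p}\leqslant t^{d/p-1}$. By~(\ref{e:chain}), H\"older's inequality and Lemma~\ref{l:decay}, along this sequence we have
\[
\int|\nabla v_k|\leqslant\|\nabla v_0\|_{L^d(P_t)}\|w_0\|_{L^q(P_t)}=O\big(t^{\,d/p-1+\eta/q}\big)\longrightarrow0 .
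\]

The closures of the holes of the large components are finitely many disjoint compact sets. By Lemma~\ref{l:conn} none of them separates $S^d$, so neither does their union. Their complement in $\R^d$ is thus a fixed connected open set on which $v_k$ is defined. By Lemma~\ref{l:sep}, $v_k$ equals $u_{H_1}$ on a fixed ball in $O(H_1)$ and $u_{H_2}$ on a fixed ball in $O(H_2)$. The Poincar\'e inequality now gives $u_{H_1}=u_{H_2}$.\hfill$\square$

\section{Construction of the manifolds}\label{s:constr}

We fix $R$, $N$ and $B$ as in Proposition~\ref{p:transmit}, and an exponent $p\in(d,p_0)$. From now on collapse refers to this exponent.

\paragraph{The white piece}
Fix $\alpha\in(d/p,1)$ and let $D$ be given by Theorem~\ref{t:BK}. Let $\Sigma=V_1\cup\dots\cup V_n$, and let $\widetilde\Sigma$ be a component of its preimage in $\Hy^n$. By Lemma~\ref{l:qc}, the stabilizer of $\widetilde\Sigma$ is quasi-convex. Quasi-convex subgroups of cocompact arithmetic lattices of simplest type are separable~\cite{BHW}. So for any $R'$ there is a finite cover $N'$ of $N$ to which $\Sigma$ lifts homeomorphically, and such that distinct $\pi_1(N')$-translates of $\widetilde\Sigma$ lie at distance at least $R'$.

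Let $W$ be obtained by cutting $N'$ along this copy of $\Sigma$. It need not be connected. Its boundary is identified, isometrically and preserving colours, with the coloured part of $\partial B$.

The universal covering of a component of $W$ is a periodic $R$-sparse polyhedron. By unicoherence of $\Hy^n$, each complementary component of $\widetilde\Sigma$ has connected frontier. So distinct boundary components $E,E'$ of this polyhedron lie in distinct translates of $\widetilde\Sigma$. If $\Lambda(E)$ and $\Lambda(E')$ violate the inequality in Theorem~\ref{t:BK} for the spherical metric, then their convex hulls lie at a distance bounded in terms of $D$. By Lemma~\ref{l:qc} we can fix $R'$ so large that this never happens.

\paragraph{The seed}
Let $T$ be given by Theorem~\ref{t:BP}. Like every non-elementary torsion-free hyperbolic group, it contains a malnormal quasi-convex free subgroup of rank two~\cite{Ka1}. Choose non-trivial generators $\gamma_1,\dots,\gamma_r$ of $\pi_1(V)$ such that consecutive ones have different axes. For large $k$, each subgroup $\langle\gamma_i^k,\gamma_{i+1}^k\rangle$ is quasi-convex and free of rank two. Along each of them we amalgamate $\pi_1(V)$ with a new copy of $T$, using its malnormal subgroup. Call the result $G_0$, and let $G_1$ be the free product of $G$ and $2m$ copies of $G_0$.

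In the Bass--Serre tree, no non-trivial element fixes two edges at a vertex of type $T$. So $G_1$ is hyperbolic, its vertex groups are quasi-convex, and the $2m$ copies of $\pi_1(V)$ form a malnormal family.

\begin{lemma}\label{l:seed}
The limit set of each copy of $\pi_1(V)$ is collapsed in $\partial G_1$.
\end{lemma}
\begin{dimo}
The limit sets of the attached copies of $T$ are collapsed, and consecutive ones meet. So one class contains the fixed points of all the $\gamma_i$. Each $\gamma_i$ preserves this class, which therefore contains $\Lambda(\pi_1(V))$.
\end{dimo}

The group $G_0$ has a classifying space obtained from $V$ by attaching finitely many cells of dimensions $1$ and $2$. We realize them by orientable $n$-dimensional handles, attached to the top of $V\times[0,1]$. This is possible because loops in an orientable $d$-manifold can be made disjoint and embedded, and have trivial normal bundles. We also take a regular neighbourhood in $\R^n$ of the given $j$-complex for $G$. We form the boundary connected sum of this neighbourhood and of $2m$ copies of the previous manifold, using their top boundaries.

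The result is a compact orientable aspherical manifold $S$ with $\pi_1(S)=G_1$, which we call the \emph{seed}. Its boundary consists of $2m$ copies of $V$ and one more component $L$. All the cores have codimension at least $3$, so $\pi_1(L)\to\pi_1(S)$ is an isomorphism.

We give $L$ the barycentric subdivision of a PL triangulation. This is a flag complex whose vertices are coloured by $1,\dots,n$. Since $L$ is orientable, we can call its top simplices black or white so that adjacent ones differ. We take the triangulation so fine that there are at least as many black simplices as vertices of $B$.

\paragraph{Gluing the pieces}
Take a copy of $B$ for each black simplex of $L$, and a copy of $W$ for each white one. Let $x$ be a point of their common coloured boundary, and let $I$ be the set of colours of the facets through $x$. We identify the copies of $x$ corresponding to two top simplices when these have the same face $\sigma$ with colours in the complement of $I$. Call the resulting space $X$.

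The link of $X$ at $x$ is the join of a round sphere with the link of $\sigma$ in $L$, the latter carrying the all-right spherical metric. So $X$ is a PL manifold with boundary, except at the vertices of $B$, where $\sigma$ is empty and the link is $L$. Let $X^\circ$ be the connected manifold obtained by removing small open cones at these vertices. Let $X^+$ be obtained from $X^\circ$ by attaching a seed to each copy of $L$.

The boundary of $X^+$ consists of copies of $V$. We distribute the copies of $B$ into non-empty ordered lists, one for each seed. We glue the $2m$ free boundary components of a seed to the inputs of the first piece in its list, and the outputs of each piece to the inputs of the next one. The outputs of the last piece are glued to each other in pairs. All the gluings are isometries. We obtain a closed connected PL manifold $M$, and we set $\Gamma=\pi_1(M)$.

\begin{prop}\label{p:hyp}
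The manifold $M$ is aspherical and $\Gamma$ is hyperbolic. The fundamental groups of the seeds, of the copies of $B$ and of the components of the copies of $W$ are quasi-convex subgroups of $\Gamma$.
\end{prop}
\begin{dimo}
We argue as in~\cite{Bel,AOS}. The truncated distances from the facets of each colour define a map from $X$ to the cone on $L$, under which only the vertices go to the apex. This gives a retraction of $X^\circ$ onto each copy of $L$. So these copies are $\pi_1$-injective, and $\pi_1(X^+)=\pi_1(X^\circ)$.

Let $\widehat X$ be the universal covering of $X^\circ$, with the cones on the lifts of $L$ put back. It is a simply connected piecewise hyperbolic complex with finitely many shapes. Its links are joins of spheres or hemispheres with all-right flag complexes, so it is CAT$(-1)$~\cite{BH}. The lifts of the copies of $B$ and $W$ are locally convex, so they are convex embedded copies of the corresponding polyhedra. The universal covering of $X^+$ is homotopy equivalent to $\widehat X$, so $X^+$ is aspherical.

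Triangulate $\widehat X$ invariantly. The group $\pi_1(X^+)$ acts on the $1$-skeleton with finite quotient and trivial edge stabilizers. This graph is hyperbolic. It is also fine, because each edge lies in finitely many triangles and a loop of bounded length bounds a disc with boundedly many triangles. So $\pi_1(X^+)$ is hyperbolic relative to the groups of the seeds~\cite{Bow2}. These are hyperbolic, so $\pi_1(X^+)$ is hyperbolic and they are quasi-convex~\cite{Osi}. The groups of the copies of $B$ and $W$ are undistorted, because their orbits in $\widehat X$ are.

The groups of the components of $\partial X^+$ form a malnormal family. Indeed, those lying in seeds fix cone points of $\widehat X$, distinct cone points have trivially intersecting stabilizers, and we have checked malnormality within one seed. Non-trivial elements of the remaining ones are loxodromic, with axes in pairwise disjoint convex subsets of $\widehat X$. We conclude by the combination theorem, applied to the graph of aspherical spaces which defines $M$.
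\end{dimo}

\paragraph{The universal covering}
The lifts to $\widetilde M$ of the copies of $B$ and $W$ will be called black and white \emph{chambers}. Each of them is a periodic $R$-sparse polyhedron truncated near its vertices, and we ignore the truncation in our notation. A maximal union of black chambers glued along lifts of $V$ is again a periodic $R$-sparse polyhedron. We call it a \emph{black block}. Each of its facets is either coloured, or is a \emph{seed facet}, that is, a lift of $V$ attached to a lifted seed.

A \emph{piece} of $\widetilde M$ is a white chamber or a black block. Every coloured facet is shared by one piece of each kind, and every ridge lies in at least two white chambers. The chambers around a point of a ridge, or along a lift of $L$, correspond to the top simplices of a connected triangulated manifold. So any two of them are joined by a \emph{gallery} of such chambers, in which consecutive terms share a facet.

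\section{Quasi-isometries preserve the pieces}\label{s:pieces}

We now recover the pieces and their facets from the $p$-equivalence relation on $\partial\Gamma$. Whenever the stabilizer of a polyhedron $P\subset\widetilde M$ is known to be quasi-convex, we identify $\Lambda(P)\subset S^d$ with its limit set in $\partial\Gamma$.

\paragraph{White chambers}
A \emph{zone} is a component of the complement in $\widetilde M$ of the interiors of the white chambers. It is a union of black chambers and lifted seeds. The white chambers are attached to the zones along their boundary components, which are simply connected by Lemma~\ref{l:qc}. By van Kampen's theorem the zones are simply connected and the incidence graph is a tree. By Lemmas~\ref{l:qc} and~\ref{l:conn} this is a tight splitting of $\Gamma$, with the zones as nodes and the white chambers as blocks.

\begin{lemma}\label{l:zone}
The limit set of every zone is collapsed.
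\end{lemma}
\begin{dimo}
By Lemma~\ref{l:seed}, the spheres of the lifts of the inputs of the first piece in each list are collapsed. By Proposition~\ref{p:transmit} the limit sets of the lifts of this piece are collapsed, and hence so are the spheres of their outputs. By induction along the list, every black chamber has collapsed limit set.

Two black chambers which share a lift of $V$ or a ridge have a common point at infinity, so they determine the same class. In a gallery around a point of a ridge or along a lift of $L$, two successive black chambers share a ridge. So black chambers which meet determine the same class, and so do all the black chambers along a given lift of $L$. The latter class is invariant under the group of the adjacent seed, so it contains its limit set. It is therefore also the class of the black chambers attached to that seed along lifts of $V$.

Thus all the black chambers in a zone determine the same class. This class is invariant under the stabilizer of the zone, so it contains its limit set.
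\end{dimo}

The next proof follows the treatment of amalgams in~\cite{Bou,BK}.

\begin{lemma}\label{l:classes}
The $p$-equivalence classes with more than one point are exactly the limit sets of the zones.
\end{lemma}
\begin{dimo}
Let $P\subset\Hy^n$ be a white chamber. Let $h$ be an $\alpha$-H\"older function on $S^d$ which takes a constant value $h(E)$ on $\Lambda(E)$, for each component $E$ of $\partial P$. Fix a basepoint $o$ in a zone. For $\gamma\in\Gamma$ let $E_\gamma$ be the component of $\partial P$ beyond which $\gamma o$ lies, and set $u(\gamma)=h(E_\gamma)$. Since the halves beyond the components of $\partial P$ have diameters tending to $0$, the function $u$ extends continuously to $\partial\Gamma$. The extension equals $h$ on $\Lambda(P)$, and $h(E)$ on the half beyond $E$.

Suppose that $\gamma,\gamma'$ are adjacent and $E_\gamma\neq E_{\gamma'}$. Then $\gamma o$, $E_\gamma$ and $E_{\gamma'}$ all lie at bounded distance from some $z\in P$. Let $|z|$ be the distance of $z$ from the origin of $\Hy^n$. Every point of a boundary component $E$ is uniformly close to a geodesic with endpoints in $\Lambda(E)$. So the spherical distance between $\Lambda(E_\gamma)$ and $\Lambda(E_{\gamma'})$ is $O(e^{-|z|})$, and $|u(\gamma)-u(\gamma')|=O(e^{-\alpha|z|})$. Each unit ball of $P$ contains $z$ for boundedly many edges, and $\alpha p>d$. Hence $u\in A_p(\Gamma)$.

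Now let $\xi\neq\xi'$ be points of $\partial\Gamma$ which do not lie in the limit set of a common zone. Assign to each of them the zone whose limit set contains it, if there is one, and otherwise its white chamber or its end of the tree. The closed segment between the two assigned objects contains a white chamber $P$, and no half beyond a component of $\partial P$ contains both $\xi$ and $\xi'$. By Theorem~\ref{t:BK} and the choice of $R'$, we can take $h$ so that $u(\xi)\neq u(\xi')$. The limit sets of the zones are pairwise disjoint, so the conclusion follows from Lemma~\ref{l:zone}.
\end{dimo}

By Lemmas~\ref{l:classes} and~\ref{l:tree}, the group $\QI(\Gamma)$ permutes the limit sets of the zones and those of the white chambers.

\paragraph{Black blocks}
A \emph{joint} is a component of the union of all the ridges and lifted seeds. A zone is obtained by attaching black blocks to joints. A block is attached along its seed facets, and along the components of the union of its ridges and truncation simplices. Since the zone is simply connected, the graph with one edge for each attaching set is a tree.

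By Lemma~\ref{l:qc}, the attaching sets of a block $P$ have quasi-convex stabilizers and disjoint limit sets. Each of them is unbounded and lies in one component $E$ of $\partial P$. The complement of its limit set in $\Lambda(P)$ contains the connected dense set $\Lambda(P)\setminus\Lambda(E)$, so it is connected and dense. We have therefore a tight splitting of the stabilizer of the zone, with the joints as nodes. In particular, the stabilizers of joints and black blocks are quasi-convex.

\begin{lemma}\label{l:inter}
Let $P$ be a white chamber and $P'$ another piece, with $\Lambda(P)\cap\Lambda(P')\neq\emptyset$. Then either $P$ and $P'$ share a facet $F$ and the intersection is $\Lambda(F)$, or the intersection is contained in the limit set of a ridge of $P$ and in that of a ridge of $P'$.
\end{lemma}
\begin{dimo}
The intersection is the limit set of the common stabilizer of $P$ and $P'$. Let $\gamma$ be a non-trivial element of this group. It acts on the copy of $\widehat X$ containing $P$, with an axis in $P$. So it preserves no lift of $V$ in that copy, and it fixes only one vertex of the tree dual to the lifts of $V$. The chambers of $P'$ are indexed by the vertices of a $\gamma$-invariant subtree, which must contain the fixed vertex. So exactly one chamber $P''$ of $P'$ lies in the same copy of $\widehat X$ as $P$. It is $\gamma$-invariant and convex, so it contains the axis of $\gamma$.

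The common stabilizer thus preserves the non-empty convex set $P\cap P''$, which lies in the boundary of both chambers. If this set meets the interior of a facet, it is a common facet. Otherwise, being convex, it lies in a single ridge of each chamber.
\end{dimo}

\begin{lemma}\label{l:joint}
The group $\QI(\Gamma)$ permutes the limit sets of the joints and those of the black blocks.
\end{lemma}
\begin{dimo}
The non-empty intersections of the limit sets of two distinct white chambers form an invariant family $\mathcal I$. By Lemma~\ref{l:inter} each member lies in the limit set of a ridge, and the limit set of each ridge lies in a member. Consider the equivalence relation on $\mathcal I$ generated by having a common point. Distinct joints have disjoint limit sets, so equivalent members belong to the same joint.

Conversely, if two ridges of one chamber meet, they share a face of dimension at least $n-4\geqslant2$, which is unbounded. Using galleries, we see that any two ridges in a joint are linked by a chain of ridges in which consecutive terms have a common point at infinity. So the classes in $\mathcal I$ correspond to the joints. The closure of the union of a class is invariant under the stabilizer of its joint, so it is the limit set of that joint. This proves the first assertion. The second one follows from Lemma~\ref{l:tree}, applied in the limit set of each zone.
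\end{dimo}

\paragraph{Facets}
We can now let $\QI(\Gamma)$ act on the set of pieces. The action preserves the two kinds of pieces.

\begin{prop}\label{p:isom}
For every $g\in\QI(\Gamma)$ and every piece $P$, the restriction of $g$ to $\Lambda(P)$ is induced by a unique isometry $P\to gP$.
\end{prop}
\begin{dimo}
Consider the non-empty intersections of $\Lambda(P)$ with the limit sets of the pieces of the other kind. By Lemmas~\ref{l:inter} and~\ref{l:span}(2), the maximal ones are the limit sets of the coloured facets of $P$.

If $P$ is black, its limit set meets those of the joints in the limit sets of its attaching sets. Among these, the spheres of the seed facets are the ones which miss the limit sets of all the white chambers.

So $g$ induces a quasi-isometry $P\to gP$ which matches the limit sets of the facets. We conclude by Proposition~\ref{p:mirror}.
\end{dimo}

\section{Main results}\label{s:main}

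\paragraph{Finite index in the quasi-isometry group}
We prove Theorem~\ref{t:main}. By Proposition~\ref{p:hyp}, it remains to show that $\Gamma$ has finite index in $Q=\QI(\Gamma)$. For a piece $P$, let $Q_P$ be the subgroup of $Q$ which fixes $\Lambda(P)$ pointwise.

Suppose that $P$ and $P'$ share a facet $F$, and let $g\in Q_P$. By Lemmas~\ref{l:inter} and~\ref{l:span}(2), $P'$ is the only piece of its kind whose limit set contains $\Lambda(F)$. So $gP'=P'$. The isometry of $P'$ given by Proposition~\ref{p:isom} fixes $\Lambda(F)$ pointwise, so it is the identity, again by Lemma~\ref{l:span}(2). Hence $Q_P=Q_{P'}$.

Call \emph{region} a component of the complement in $\widetilde M$ of the interiors of the lifted seeds. We have just seen that $Q_P$ depends only on the region $Y$ containing $P$, so we can denote it by $Q_Y$. Since $X^\circ$ is connected, $\Gamma$ acts transitively on the regions.

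The action of $\Gamma$ on $Q/Q_Y$ is free, because no non-trivial element of $\Gamma$ fixes the limit set of a piece pointwise. We claim that it has finitely many orbits. Choose a white chamber $P\subset Y$ which has a vertex. The group $\mathrm{Isom}(P)$ permutes the discrete set of vertices with finite stabilizers, so it contains the stabilizer of $P$ in $\Gamma$ with finite index. By Proposition~\ref{p:isom}, the quotient by $Q_P$ of the stabilizer of $P$ in $Q$ embeds in $\mathrm{Isom}(P)$. Since $\Gamma$ has finitely many orbits of pieces, the claim follows.

Now take a lifted seed. Let $Y$ be the region which meets it along a lift of $L$, and let $Y'$ be a region which meets it along a seed facet $F$. The group of the seed preserves $Y$. So its limit set, which contains $\Lambda(F)$, lies in the closure of the union of the limit sets of the pieces of $Y$. An element of $Q_Y$ therefore fixes $\Lambda(F)$ pointwise. Distinct seed facets have disjoint limit sets, by malnormality. So this element preserves the black block containing $F$, and acts on it as the identity. Thus $Q_Y\subset Q_{Y'}$.

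To get the reverse inclusion, write $Y'=\gamma Y$ with $\gamma\in\Gamma$. Then $Q_Y\subset\gamma Q_Y\gamma^{-1}$, so the formula $gQ_Y\mapsto g\gamma Q_Y$ defines a surjective $\Gamma$-equivariant self-map of $Q/Q_Y$. It induces a bijection of the finite set of $\Gamma$-orbits. Since the action is free, the map is injective, and this means that $Q_Y=\gamma Q_Y\gamma^{-1}=Q_{Y'}$.

Since $\widetilde M$ is connected, $Q_Y$ is the same for all regions. It thus fixes a dense subset of $\partial\Gamma$, and is trivial. Hence $\Gamma$ has finitely many orbits in $Q$.\hfill$\square$

\paragraph{Quasi-isometric rigidity}
We prove Corollary~\ref{c:rigid} by a standard argument. A quasi-isometry $f:\Gamma'\to\Gamma$ conjugates the left translations of $\Gamma'$ to uniform quasi-isometries of $\Gamma$, and so defines a homomorphism $\rho:\Gamma'\to Q$. By Theorem~\ref{t:main}, the inclusion of $\Gamma$ in the finitely generated group $Q$ is a quasi-isometry. Uniform quasi-isometries of $Q$ with the same boundary map lie at uniformly bounded distance. Evaluating at $f(1)$, we see that $\rho$ lies at bounded distance from $f$. So $\rho$ is a quasi-isometry, which means that its kernel is finite and its image has finite index.

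If $\Gamma'=\pi_1(M')$, then $\Gamma'$ is torsion-free and $\rho$ is injective. The subgroup $\Gamma\cap\rho(\Gamma')$ defines homotopy equivalent finite covers of $M$ and $M'$. These covers are homeomorphic, since closed aspherical manifolds of dimension at least $5$ with isomorphic hyperbolic fundamental groups are homeomorphic~\cite{BL}.\hfill$\square$

\paragraph{Infinitely many examples}
We prove Corollary~\ref{c:many}. The infimum of the exponents $p'$ for which $A_{p'}(\Gamma)$ separates the points of $\partial\Gamma$ is a finite quasi-isometry invariant. We can make it arbitrarily large by applying Theorem~\ref{t:main}, with $j=2$, to the groups $G$ provided by Theorem~\ref{t:BP} for larger and larger exponents.\hfill$\square$

\end{document}
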